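\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\allowdisplaybreaks

\begin{document}
\title{Hole probabilities of the two-dimensional Coulomb gas at any temperature: detachment of the droplet from a hard wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
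We study the probability that a region $G$ in the bulk of a two-dimensional Coulomb gas with $n$ points is empty, at an arbitrary inverse temperature $\beta>0$. If $\partial G$ is analytic and the equilibrium density is constant near $\overline G$, we prove that this probability equals
\[
\exp\Big(C_1n^2+C_2\,n\ln n+C_3\,n+C_4\sqrt n\,(\ln n)^{3/2}+\bigO(\sqrt n\,\ln n\,\ln\ln n)\Big).
\]
The constant $C_4$ is an explicit multiple of $(\beta-4)_+^{3/2}$, so the free energy of a hard wall has a phase transition at $\beta=4$. We identify the mechanism for general potentials. When $\beta>4$, the wall collects more points than the equilibrium measure predicts, by an amount of order $\sqrt{n\ln n}$. The rest of the gas then detaches from the wall, across a gap of order $\sqrt{(\ln n)/n}$ whose width and density profile we determine.
\end{abstract}

\section{Introduction and statement of results}

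Planar Coulomb gases with hard walls have been studied intensively in the determinantal case $\beta=2$. Under rotation invariance, there are precise expansions for hole probabilities and partition functions \cite{For,Ch1,AFLS,Noda} and for counting statistics near the wall \cite{ACCL1,ACCL}. In particular, Ameur, Charlier, Cronvall and Lenells \cite{ACCL} treat a gas which is cut in two by an annular wall. Local universality at a general wall was proved in \cite{CW}, again for $\beta=2$.

For other values of $\beta$, to our knowledge only the term of order $n^2$ of the hole probability has been established \cite{JLM,Adh,Ch2}. The free energy expansions of \cite{LS,BBNY,AS} require an equilibrium measure with bounded density, whereas a hard wall carries a singular component. In this paper we treat all $\beta>0$ and walls of general shape. We find that the picture suggested by $\beta=2$ breaks down when $\beta>4$.

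\medskip The Coulomb gas with potential $Q:\C\to\R$ has the probability density
\begin{equation}\label{gas}
\frac1{Z_n}\prod_{1\le j<k\le n}|z_j-z_k|^{\beta}\prod_{j=1}^ne^{-\frac\beta2nQ(z_j)},\qquad z_1,\dots,z_n\in\C.
\end{equation}
We assume that $Q$ is locally H\"older continuous with $\liminf_{z\to\infty}Q(z)/\ln|z|>2$. The equilibrium measure $\mu$ minimizes $I[\nu]=\iint\ln\frac1{|z-w|}\,d\nu\,d\nu+\int Q\,d\nu$ among probability measures. We assume that $\mu(D(z,r))\le Cr^\theta$ for some $\theta>0$ and all disks $D(z,r)$.

Let $G$ be a nonempty open set whose closure lies in the interior of the droplet $\supp\mu$. We assume that $\partial G$ consists of finitely many disjoint real-analytic Jordan curves, with $G$ on one side of each. We also assume that, near $\overline G$, the potential is smooth and the density
\[
\rho:=\frac{\Delta Q}{4\pi},\qquad \Delta=\partial_x^2+\partial_y^2,
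\]
of $\mu$ with respect to the area measure $dA$ is positive.

Conditioning \eqref{gas} on the event $\mathcal H$ that no point lies in $G$ produces a gas with a hard wall along $\partial G$. Its equilibrium measure is obtained by balayage \cite{SaTo,Adh}:
\[
\mu_h=\one_{\C\setminus G}\,\mu+\sigma(z)\,|dz|\big|_{\partial G}.
\]
Here $2\pi\sigma$ is the inner normal derivative of $\int_G\mathsf G_G(\cdot,w)\,d\mu(w)$, and $\mathsf G_G(z,w)=\ln\frac1{|z-w|}+\bigO(1)$ is the Green function of $G$. The function $\sigma$ is smooth and positive. It is real-analytic if $\rho$ is constant near $\overline G$.

\begin{theorem}[Hole probabilities at any temperature]\label{thm:hole}
Let $\beta>0$, and suppose that $\rho$ is constant near $\overline G$. As $n\to+\infty$,
\[
\mathbb P(\mathcal H)=\exp\Big(C_1n^2+C_2\,n\ln n+C_3\,n+C_4\sqrt n\,(\ln n)^{3/2}+\bigO(\sqrt n\,\ln n\,\ln\ln n)\Big),
\]
where
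\begin{align*}
C_1&=-\frac\beta2\iint_{G\times G}\mathsf G_G\,d\mu\,d\mu,
&C_2&=\Big(\frac\beta4-1\Big)\mu(G),\\
C_3&=c(\beta)\mu(G)+\Big(\frac\beta4-1\Big)\int_{\partial G}\sigma\ln\frac{\sigma^2}{\rho}\,|dz|,
&C_4&=\frac{(\beta-4)_+^{3/2}}{12}\sqrt{\frac{\rho}{\pi\beta}}\;|\partial G|.
\end{align*}
Here $x_+=\max(x,0)$, $|\partial G|$ is the length of $\partial G$, and $c(\beta)$ depends only on $\beta$.
\end{theorem}

\begin{remark}(The disk.)
For $Q=|z|^2$ and a disk $G$ of radius $r$, we obtain
\[
C_1=-\frac{\beta r^4}8,\quad C_2=\Big(\frac\beta4-1\Big)r^2,\quad C_3=r^2\Big(c(\beta)+\Big(\frac\beta4-1\Big)\ln\frac{r^2}{4\pi}\Big),\quad C_4=\frac{r(\beta-4)_+^{3/2}}{6\sqrt\beta}.
\]
For $\beta=2$ this agrees with \cite{For,Ch1}, and the comparison gives $c(2)=1-\ln(2\sqrt2\,\pi)$. In general $c(\beta)$ is the difference of the two thermodynamic limits in Lemmas \ref{lem:wall} and \ref{lem:bulk}. We have no closed formula for it.
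\end{remark}

\begin{remark}(Phase transition.)
In the known expansions at $\beta=2$, the term of order $n$ is followed by a term of order $\sqrt n$. By Theorem \ref{thm:hole}, no expansion of that form holds for $\beta>4$, and $C_4$ is not analytic at $\beta=4$. This is a surface transition. It says nothing about crystallization in the bulk.
\end{remark}

Our second theorem describes the transition geometrically, and does not require $\rho$ to be constant. For $z\notin G$ near $\partial G$, let $d(z)$ be the distance to $\partial G$ and let $p(z)$ be the nearest point of $\partial G$. Let $R_n$ be the one-point function of the conditioned gas, so that $\int R_n\,dA=n$. For a component $\Gamma$ of $\partial G$, let $\mathrm N_\Gamma(y)$ be the number of points within distance $y$ of $\Gamma$. Define
\begin{equation}\label{gap}
g(p):=\sqrt{\frac{(\beta-4)_+}{\beta\,\Delta Q(p)}\,\frac{\ln n}{n}},\qquad p\in\partial G.
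\end{equation}

\begin{theorem}[Detachment from the wall]\label{thm:gap}
Let $\beta>0$. The following hold for the gas conditioned on $\mathcal H$, as $n\to+\infty$.
\begin{itemize}
\item[(i)] For fixed $t>0$ and $y=t\sqrt{(\ln n)/n}$,
\[
\E\,\bigg|\mathrm N_\Gamma(y)-n\int_\Gamma\sigma\,|dz|-n\int_\Gamma\rho\,\max(y,g)\,|dz|\bigg|=\bigO\big(\sqrt{n\ln\ln n}\big).
\]
\item[(ii)] Uniformly for $n^{-1/2}\le d(z)\le n^{-1/2}\ln n$, with $p=p(z)$,
\[
R_n(z)=n\exp\Big(-\pi\beta n\rho(p)\big(g(p)-d(z)\big)_+^2+\bigO(\ln\ln n)\Big).
\]
\end{itemize}
\end{theorem}

Thus for $\beta>4$ the points which should fill the layer $\{0<d<g\}$ have moved to the wall. Theorem \ref{thm:gap} applies in particular to the potentials $|z|^{2b}$, $b>0$, with the annular wall of \cite{ACCL}.

\begin{corollary}[An empty ring]
Let $\beta>6$ and $0<a<1-\sqrt{2/(\beta-4)}$. With probability tending to $1$, the conditioned gas has no point $z$ with $n^{-1/2}\le d(z)\le a\,g(p(z))$.
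\end{corollary}
\begin{proof}
By Theorem \ref{thm:gap}(ii), the expected number of such points is at most $n^{\frac12-\frac{\beta-4}4(1-a)^2+o(1)}$.
\end{proof}

\begin{remark}(Interpretation.)
A point gains $(\frac\beta4-1)\ln n$ in logarithmic weight when it moves from the bulk, where the spacing is $n^{-1/2}$, to the wall, where the spacing is $n^{-1}$. Emptying a layer of width $x$ also charges a capacitor. The net gain per unit length is $(\frac\beta4-1)n\rho x\ln n-\frac{\pi\beta}3n^2\rho^2x^3$. Its maximum over $x\ge0$ is attained at $x=g$ and gives $C_4$. A similar balance underlies the physical theory of charge inversion \cite{GNS}. For a charged line without a bulk, \v Samaj and Trizac \cite{ST} observed, from finite-size computations at $\beta=2,4,6$, that the decay of the density changes at low temperature.
\end{remark}

\textbf{Outline of proof.} We identify a configuration $X=\{z_j\}$ with $\sum\delta_{z_j}$, and we write $X^j=X\setminus\{z_j\}$. For a background measure $m$ of integer mass $N$ and a reference measure $\lambda$, define
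\begin{gather*}
V_m(z)=\int\ln|z-\xi|\,dm(\xi),\qquad U_X(z)=\sum_j\ln|z-z_j|-V_m(z),\\
F(X,m)=-\sum_{j<k}\ln|z_j-z_k|+\sum_jV_m(z_j)-\frac12\int V_m\,dm,\qquad
K(m,\lambda)=\frac1{N!}\int e^{-\beta F(X,m)}\,d\lambda^{\otimes N}.
\end{gather*}
The corresponding probability measure is called the gas $(m,\lambda)$. By \cite[Theorem I.1.3]{SaTo}, $q=Q/2-V_\mu-\mathrm{const}$ is nonnegative and vanishes on $\supp\mu$, for a suitable constant. Put $\lambda_0=e^{-\beta nq}dA$ and $\lambda_h=\one_{\C\setminus G}\lambda_0$. Then $Z_n=n!\,e^{-\beta n^2I[\mu]/2}K(n\mu,\lambda_0)$. Since $V_{\mu_h}=V_\mu$ off $G$, the conditioned gas is $(n\mu_h,\lambda_h)$. Moreover $I[\mu_h]-I[\mu]=\iint\mathsf G_G\,d\mu\,d\mu$, so
\begin{equation}\label{start}
\mathbb P(\mathcal H)=e^{C_1n^2}\,\frac{K(n\mu_h,\lambda_h)}{K(n\mu,\lambda_0)}.
\end{equation}

In Section \ref{sec:gap} we determine the potential near the wall up to $\bigO(\ln\ln n)$. The main step moves one point from a position $z$ to the wall, or back, while sliding the points on the wall to make room for it. The landing point is distributed according to harmonic measure, and the displacement is chosen to have mean zero. All first-order terms then cancel exactly.

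In Section \ref{sec:hole} we use this result to compute the cost of separating the wall from the bulk. This produces $C_4$. We then evaluate the free energies of the two separated parts up to $\bigO(\sqrt n\ln n)$. Appendix \ref{app} contains the a priori estimates.

Several tools come from earlier work. The use of Lagrange polynomials in Appendix \ref{app} follows \cite{Am,AR}. Averaging a point over harmonic measure, and the subharmonicity of the one-point function, appear in \cite{Th}. Changes of variables in log-gases go back to \cite{Joh}. Smeared charges, Dirichlet-type subadditivity and the gluing of electric fields are adapted from \cite{LS,AS}.

\medskip Throughout, $L=\ln n$ and $\kappa=\frac14-\frac1\beta$. The integer $n$ is large, and $c,C$ denote positive constants independent of $n$. We write $\ln_+=\max(\ln,0)$, and $\|\cdot\|$ is the total variation norm.

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

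Section \ref{sec:hole} will require a family of backgrounds. Fix $M_0>0$. For $0\le s\le M_0L/\sqrt n$, let $m_s$ be obtained from $n\mu_h$ by moving the mass in $\{0<d<s\}$ to $\partial G$ along the normals. In this section $m=m_s$, the configuration $X$ is sampled from the gas $(m_s,\lambda_h)$, and all estimates are uniform in $s$. Theorem \ref{thm:gap} concerns $s=0$.

Fix a small neighborhood $\mathcal N$ of $\partial G$. On $\partial G$, the measure $m$ has a density $n\sigma_s$, with $\sigma_s$ uniformly smooth and positive. The function $V_m/n$ is uniformly Lipschitz on $\mathcal N$, and has bounded second derivatives on $\mathcal N\setminus\overline G$.

Let $H(X)=\sum_{j<k}\ln|z_j-z_k|-\sum_jV_m(z_j)$, so that $H(Y\cup\{z\})=H(Y)+U_Y(z)$. On configurations $Y$ of $n-1$ points, define the measure $\Pi(dY)=ne^{\beta H(Y)}d\lambda_h^{\otimes(n-1)}/\int e^{\beta H}d\lambda_h^{\otimes n}$. Then
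\begin{equation}\label{campbell}
\E\sum_jf(z_j,X^j)=\iint f(z,Y)\,e^{\beta U_Y(z)}\,\Pi(dY)\,\lambda_h(dz).
\end{equation}
Hence $R(z):=\int e^{\beta U_Y(z)}\Pi(dY)$ is the one-point function on $\mathcal N\setminus G$. The function $\ln R+\beta V_m$ is subharmonic in $\C$.

Call a configuration $X$ of $n$ or $n-1$ distinct points of $\C\setminus\overline G$ \emph{regular} if
\[
-K_0L-\ln_+\frac1{\dist(z,X)}\le U_X(z)\le K_0L,\qquad z\in\mathcal N.
\]
By Lemma \ref{lem:apriori}, the probability that $X$ or some $X^j$ is irregular is smaller than any prescribed power of $1/n$ if $K_0$ is large. Using also \eqref{markov}, we fix $K_0$ so that this probability is at most $n^{-2}$ and, for $z\in\mathcal N$,
\begin{equation}\label{crude}
R(z)\le n^C,\qquad\int_{Y\text{ irregular}}e^{\beta U_Y(z)}\,\Pi(dY)\le n^{-\beta},\qquad\E\,U_X(z)^2\le CL^2.
\end{equation}
For regular $X$, the mean of $|U_X|$ over a disk, rectangle or smooth arc in $\mathcal N$ with dimensions at least $n^{-2}$ is $\bigO(L)$. We combine this with
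\begin{equation}\label{green}
\int f\,d(X-m)=\frac1{2\pi}\int U_X\,\Delta f\,dA,\qquad f\in C^2_c(\C).
\end{equation}
In particular, a small disk $D(z,r)$ near $\partial G$ with $r\ge n^{-2}$ contains at most $C(L+m(D(z,2r)))$ points.

\begin{lemma}\label{lem:density}
Let $z\notin G$. If $n^{-3/2}\le d(z)\le L^4/\sqrt n$, then $R(z)\le L^Cd(z)^{-2}$. If $d(z)\le1/(nL)$, then $R(z)\le CL^3n^2$.
\end{lemma}
\begin{proof}
Let $r=\frac14\min(d(z),n^{-1/2})$. On $D(z,r)$, the function $V_m$ is affine up to $\bigO(1)$. The sub-mean value inequality gives $R(z)\le Cr^{-2}\,\E X(D(z,r))\le CLr^{-2}$, which proves the first claim.

For the second, apply the maximum principle to $\ln R+\beta V_m$ in $D(z,1/n)$ with the set $\{\xi\notin G:d(\xi)\ge1/(nL)\}$ removed. On the removed set, $R\le CL^3n^2$. The rest of the boundary has harmonic measure $\bigO(1/L)$, and $\ln R\le CL$ there. Finally, $V_m$ varies by $\bigO(1)$ on the disk.
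\end{proof}

Let $z\notin\overline G$ be close to a component $\Gamma$ of $\partial G$, and let $D$ be the component of $\hat\C\setminus\Gamma$ containing $z$. Let $\omega_z$ be the harmonic measure of $D$ at $z$. Define
\[
\overline U_X(z)=\int U_X\,d\omega_z,\qquad w_X=U_X-\overline U_X,\qquad\mathsf A(z)=n^2\big(n\,d(z)\big)^{-\beta/2}.
\]
Then $w_X=0$ on $\Gamma$, and $\Delta w_X=2\pi(X-m)$ in $D\cap\mathcal N$. By \eqref{crude}, $\E w_X(z)^2\le CL^2$. For regular $X$, we have $|\overline U_X(z)|\le C\ln(n/d(z))$.

\begin{proposition}\label{prop:transfer}
Let $0<d(z)\le n^{-1/3}$. Then
\begin{equation}\label{down}
\int_{Y\ \mathrm{regular}}e^{\beta\overline U_Y(z)}\,\Pi(dY)\le L^C\mathsf A(z).
\end{equation}
If also $d(z)\ge L^4/n$, then
\begin{equation}\label{up}
R(z)\ge L^{-C}\mathsf A(z)\,\E\big[\one_{X\ \mathrm{regular}}\,e^{\beta w_X(z)}\big].
\end{equation}
\end{proposition}

If $d(z)\le L^4/n$, then \eqref{down} follows from Jensen's inequality and Lemma \ref{lem:density}. We now prepare the proof for $d(z)\ge L^4/n$.

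Composing a Riemann map of $D$ with a M\"obius map, we obtain a conformal map $\psi$ from the upper half-plane onto $D$ with $|\psi'(0)|=1$ and $\psi(iy)=z$, where $y=d(z)+\bigO(d(z)^2)$. These maps extend analytically to a fixed neighborhood of $0$, with uniform bounds. Put $p=\psi(0)$, and rotate the plane so that $\psi'(0)=1$.

We use $\zeta=x+it$ as the coordinate of $\xi=\psi(\zeta)$, and we identify $a\in\R$ with $\psi(a)\in\Gamma$. Within distance $10Ly$ of $p$, this chart is an isometry up to a relative error $\bigO(n^{-1/4})$. The measure $\omega_z$ is the Cauchy law $\frac{y\,dx}{\pi(x^2+y^2)}$. Let $\omega$ be this law conditioned on $|x|\le Ly$, and set
\[
\ell=L^2/n,\qquad\sigma_*=\sigma_s(p),\qquad\epsilon(r)=\sqrt{\ell/r}+n^{-1/4}.
\]
The sum of $\epsilon(r)$ over dyadic $r\in[\ell,y]$ is bounded. A regular configuration $X$ has the following properties, for $|a|\le Ly$ and $|\xi-p|\le3Ly$.
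\begin{itemize}
\item[(P1)] $\int U_X\,d\omega=\overline U_X(z)+\bigO(1)$, and $X(D(\xi,r))\le Cnr$ for $r\ge\ell$.
\item[(P2)] Let $\ell\le r\le y$. Among the points in $\{|x-a|\le r,\ t\le r\}$, all but $\bigO(nr\epsilon(r))$ have $t\le\sqrt{\ell r}$. The number with $x$ in a given interval $J\subset[a-r,a+r]$ is $n\sigma_*|J|+\bigO(nr\epsilon(r))$.
\item[(P3)] $\big|\sum_{\xi'\in X,\,|\xi'-\xi|>5Ly}(\xi-\xi')^{-1}\big|\le Cn$.
\end{itemize}
Indeed, (P1) holds because the discarded part of $\omega_z$ has mass $\bigO(1/L)$, and by the bound after \eqref{green}. For (P2), let $\delta=\sqrt{\ell r}$. Apply \eqref{green} to majorants and minorants of the indicators of $J\times[-\delta,\delta]$ and $J\times[-r,r]$, smoothed at scale $\delta/4$. The total error is $\bigO(Lr/\delta+n\delta+n^{3/4}r)=\bigO(nr\epsilon(r))$. For (P3), convolve $U_X+V_m$ with a radial bump of radius $5Ly$. The gradient of the result is $\bigO(1/y+n)$, and by (P1) the points within distance $5Ly$ contribute $\bigO(n)$ to it.

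\medskip Let $\Theta$ be smooth and odd, with $|\Theta|\le1$, $\Theta=0$ on $[0,1]$ and $\Theta=1$ on $[2,\infty)$. Let $0\le\chi\le1$ be smooth and radial, equal to $1$ on $D(0,\frac14)$ and supported in $D(0,\frac12)$. Define
\[
\phi_a(\zeta)=\frac1{2n\sigma_*}\,\Theta\Big(\frac{x-a}{t+\ell}\Big)\,\chi\Big(\frac{\zeta-a}y\Big),\qquad\bar\phi=\int\phi_a\,\omega(da),\qquad v_a=\phi_a-\bar\phi.
\]
These functions are $\bigO(1/n)$ and vanish outside the window $\{|x|\le2Ly,\ t\le y/2\}$. On its support, $\phi_a$ satisfies $n|\nabla\phi_a|\le C(t+\ell)^{-1}\one_{|x-a|\le2(t+\ell)}+C/y$. Hence, integrating in $a$ for the second bound,
\begin{equation}\label{gradients}
|\nabla\phi_a|\le\frac C{n(|\zeta-a|+\ell)},\qquad|\nabla\bar\phi|\le\frac C{n(|\zeta|+y)}.
\end{equation}
Therefore $\Phi_a^\pm:\zeta\mapsto\zeta\pm v_a(\zeta)$ defines a diffeomorphism of $\C\setminus G$. The map $\Phi_a^+$ opens a slot for one point at $a$, and $\Phi_a^-$ closes one. Let $J_a^\pm(X)$ be the product of the Jacobians of $\Phi_a^\pm$ at the points of $X$.

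\begin{lemma}\label{lem:transport}
Let $X$ be regular. Then
\begin{equation}\label{T1}
\int\Big(H(\Phi_a^\pm X)+\frac1\beta\ln J_a^\pm(X)\Big)\,\omega(da)\ge H(X)-\frac12\ln(ny)-C\ln L.
\end{equation}
Moreover, let $|a|\le Ly$, let $\xi_0=\psi(\zeta_0)\notin G$ with $|\zeta_0-a|\le\ell/2$, and let $Y=X\setminus\{\xi_0\}$. Then
\begin{equation}\label{T2}
U_{\Phi_a^\pm Y}(\Phi_a^\pm\xi_0)=U_Y(\xi_0)\pm\ln(ny)+\bigO(\ln L).
\end{equation}
\end{lemma}
\begin{proof}
Write $\Phi=\Phi_a^\pm$ and $(\Phi\xi-\Phi\xi')/(\xi-\xi')=1+\mathsf D(\xi,\xi')$. Put
\[
k(\xi,\xi')=\frac1{n(|\xi-a|+|\xi'-a|+\ell)},\qquad\bar k(\xi,\xi')=\frac1{n(|\xi-p|+|\xi'-p|+y)}.
\]
By \eqref{gradients}, the difference quotients of $\phi_a$ and $\bar\phi$ are $\bigO(k)$ and $\bigO(\bar k)$, respectively. Taylor's formula for $\psi$ gives
\begin{equation}\label{Dexp}
\mathsf D=\pm\frac{v_a(\xi)-v_a(\xi')}{\xi-\xi'}+\bigO\big(n^{-1/4}(k+\bar k)\big),\qquad\mathsf D=\mathsf D_{\rm lin}+\bigO\big(n^{-1}(k+\bar k)\big),
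\end{equation}
where $\mathsf D_{\rm lin}$, the difference quotient of $\pm v_a\psi'$, is linear in $v_a$.

Let $\sum'$ run over unordered pairs of points of $X$ with at least one point in the window. For all other pairs, $\mathsf D=0$. Summing over dyadic scales with (P1), we find
\[
\sum{}'k^2\le CL,\qquad\sum{}'(\bar k^2+k\bar k)\le C\ln L,\qquad\sum{}'(k+\bar k)^3\le C,\qquad\sum{}'(k+\bar k)\le Cn.
\]
Likewise, the pairs not contained in $\mathcal S=\{|x-a|\le y/10,\ t\le y/10\}$ contribute only $\bigO(\ln L)$ to $\sum'k^2$.

We have $\ln|1+\mathsf D|\ge\operatorname{Re}\mathsf D-\frac12|\mathsf D|^2-C|\mathsf D|^3$. The change in $\sum V_m(z_j)$ is linear in $v_a$ up to $\bigO(n\sum v_a(z_j)^2)=\bigO(1)$. Similarly, $\ln J_a^\pm$ is linear in $v_a$ up to $\bigO(\sum(|\nabla v_a|^2+v_a^2)(z_j))=\bigO(1)$. Since $\int v_a\,\omega(da)=0$, all linear terms disappear on averaging. Thus \eqref{T1} follows from
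\begin{equation}\label{pairs}
\sum_{\{\xi,\xi'\}\subset X\cap\mathcal S}\frac{(\phi_a(\xi)-\phi_a(\xi'))^2}{|\zeta-\zeta'|^2}\le\ln\frac y\ell+C.
\end{equation}

To prove \eqref{pairs}, consider the cone $\{|x-a|<2(t+\ell)\}$. By (P2), it contains $\bigO(nr\epsilon(r))$ points within distance $r$ of $a$. The pairs with a point in the cone therefore contribute at most $C\sum_{r\text{ dyadic}}\epsilon(r)=\bigO(1)$. On the rest of $\mathcal S$ we have $\phi_a=\operatorname{sign}(x-a)/(2n\sigma_*)$. So only pairs on opposite sides of the cone remain, and each contributes at most $(n\sigma_*)^{-2}(x-x')^{-2}$. By (P2), at most $\frac12(n\sigma_*r)^2(1+C\epsilon(r))$ of them have $|x-x'|\le r$, and none has $|x-x'|\le\ell$. Integration by parts in $r$ gives \eqref{pairs}.

For \eqref{T2}, we must evaluate $\sum_{\xi\in Y}\ln|1+\mathsf D(\xi,\xi_0)|$, since $V_m(\xi_0)$ changes by $\bigO(1)$. By (P1), $\sum_\xi|\mathsf D|^2=\bigO(1)$. The points with $|\xi-\xi_0|>5Ly$ do not move, and by (P3) they contribute $\bigO(1)$. For the other points we use \eqref{Dexp} and $\phi_a(\xi_0)=0$. The term $\bar\phi$ contributes $\bigO(\sum_\xi\bar k)=\bigO(\ln L)$. In the term $\phi_a$, the points in the cone or outside $\mathcal S$ contribute $\bigO(1)$. By (P2), the remaining points give
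\[
\pm\frac1{2n\sigma_*}\sum\operatorname{Re}\frac{\operatorname{sign}(x-a)}{\xi-\xi_0}=\pm\frac1{2n\sigma_*}\sum\frac1{|x-a|}+\bigO(1)=\pm\ln\frac y\ell+\bigO(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transfer}]
For $\Phi=\Phi_a^\pm$ and any $\xi$, a change of variables gives
\begin{equation}\label{cov}
R(\xi)=\int\exp\Big(\beta\big[U_{\Phi Y}(\xi)+H(\Phi Y)-H(Y)\big]\Big)J_a^\pm(Y)\,\Pi(dY).
\end{equation}
Take $\Phi=\Phi_a^+$ and $\xi=\Phi a\in\Gamma$, so that $R(\xi)\le CL^3n^2$. Restrict to regular $Y$, average over $a$ with respect to $\omega$, and apply Jensen's inequality. Lemma \ref{lem:transport} and (P1) yield
\[
CL^3n^2\ge L^{-C}(ny)^{\beta/2}\int_{Y\text{ regular}}e^{\beta\overline U_Y(z)}\,\Pi(dY),
\]
which is \eqref{down}.

For \eqref{up} we must choose which point to remove from the wall. Let $B_a=\{|\zeta-a|\le\ell/2,\ t\ge0\}$. We claim that for regular $X$ there are points $z_{j(a)}\in B_a$ such that
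\begin{equation}\label{select}
\int U_{X^{j(a)}}(z_{j(a)})\,\omega(da)\le\overline U_X(z)+\ln n+C.
\end{equation}
Let $\tilde X$ be obtained by spreading each point uniformly over a circle of radius $1/n$. Let $u=V_{\tilde X}-V_m$ and $f=\chi((\zeta-a)/\ell)$. Then $u=\bigO(L)$ near $\Gamma$, and
\[
2\pi\int fu\,d(\tilde X-m)=-\int f|\nabla u|^2\,dA+\frac12\int u^2\Delta f\,dA\le CL^2.
\]
By subharmonicity, the mean of $u$ over the circle around $z_j$ is at least $U_{X^j}(z_j)-\ln n-C$. Only $\bigO(L^2)$ circles are involved, and $f$ varies by $\bigO(L^{-2})$ on each. Hence
\[
\sum_jf(z_j)\big(U_{X^j}(z_j)-\ln n\big)\le\int fu\,dm+CL^2.
\]
Also $\sum_jf(z_j)=\int f\,dm+\bigO(L)$, and $\int f\,dm$ is of order $L^2$. If $j(a)$ minimizes $U_{X^j}(z_j)$ over the points of $B_a$, it follows that
\[
U_{X^{j(a)}}(z_{j(a)})\le\ln n+\frac{\int_\R fu\,dx}{\int_\R f\,dx}+C.
\]
Smoothing at scale $\ell$ changes $\omega$ by $\bigO(\ell/y)=\bigO(L^{-2})$ in total variation. By (P1), $\int(u-U_X)\,d\omega=\bigO(1)$. This proves \eqref{select}.

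Now take $\Phi=\Phi_a^-$ and $\xi=z$ in \eqref{cov}, and multiply by the area of $B_a$. By \eqref{campbell},
\[
C\ell^2R(z)\ge\E\sum_{z_j\in B_a}\exp\Big(\beta\big[U_{\Phi X^j}(z)+H(\Phi X^j)-H(X)\big]\Big)J_a^-(X^j).
\]
We keep only regular $X$ and $j=j(a)$. Then $J_a^-(X^j)\ge cJ_a^-(X)$. By \eqref{T2},
\[
H(\Phi X^j)=H(\Phi X)-U_{X^j}(z_j)+\ln(ny)+\bigO(\ln L).
\]
Only points in the window move, so (P1) gives $U_{\Phi X^j}(z)=U_X(z)-\ln y+\bigO(\ln L)$. We average over $a$ and use Jensen's inequality, \eqref{T1} and \eqref{select}. The resulting exponent is at least $\beta(w_X(z)-\frac12\ln(ny))-C\ln L$, and \eqref{up} follows.
\end{proof}

We next determine $w_X$ in the range
\begin{equation}\label{range}
L^{-1}\le\sqrt n\,d(z)\le L^2,\qquad\text{where}\quad\mathsf A(z)=n^{1-\beta\kappa}L^{\bigO(1)}.
\end{equation}
Given such a point $z$, evaluate $\rho$ and $g$ at $p(z)$, and define
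\begin{equation}\label{profile}
h_s(t)=\begin{cases}2\kappa\ln(1+nt),&\beta\le4,\\[2pt]2\pi n\rho\int_s^{g_s}\min(t,t')\,dt',&\beta>4,\end{cases}\qquad g_s=\sqrt{s^2+g^2}.
\end{equation}
For $\beta>4$ we have $\pi n\rho g^2=\kappa L$, and so $h_s(t)=\kappa L-\pi n\rho(g_s-t)_+^2$ for $t\ge s$. For $\beta\le4$, we have $h_s(d(z))=\kappa L+\bigO(\ln L)$ in the range \eqref{range}.

\begin{proposition}\label{prop:profile}
In the range \eqref{range}, $\E\,|w_X(z)-h_s(d(z))|\le C\ln L$.
\end{proposition}
\begin{proof}
\emph{Lower bound.} Let $\Omega=\{|\zeta|<Ly,\ t>0\}$ and $h=h_s\circ d$. Then $h=0$ on $\Gamma$, and in $\Omega$
\[
|h|\le CL,\qquad|\nabla h|\le CL/d,\qquad\Delta h\ge-2\pi m-n^{2/3}.
\]
Moreover $\mathsf Ae^{\beta h}\le L^Cd^{-2}$ at the points of $\Omega$ with $d\ge1/(nL^2)$. This is immediate for $\beta\le4$. For $\beta>4$, it holds because $h=\bigO(1)$ for $d\le(nL)^{-1/2}$ and $h\le\kappa L$ everywhere.

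Let $b$ be a large constant and $d_j=d(z_j)$. Call $z_j\in\Omega$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item[(a)] $d_j<1/(nL^2)$;
\item[(b)] $w_{X^j}(z_j)\le h(z_j)-b\ln L$;
\item[(c)] the mean of $e^{\beta(U_{X^j}-U_{X^j}(z_j))}$ over $D(z_j,d_jL^{-4})$ exceeds $L^b$.
\end{itemize}
The points of type (a) have intensity at most $CL^3n^2$. Where $d\ge1/(nL^2)$, those of type (b) have intensity at most $L^{C-\beta b}d^{-2}+n^{-\beta}$, by \eqref{campbell}, \eqref{crude} and \eqref{down}. Those of type (c) have intensity at most $L^{C-b}d^{-2}$, by \eqref{campbell}, Markov's inequality and Lemma \ref{lem:density}. The Green function of $D$ satisfies $\int_\R\mathsf G_D(z,\psi(x+it))\,dx=2\pi\min(y,t)$. Hence, for large $b$,
\begin{equation}\label{exc}
\E\sum_{z_j\text{ exceptional}}\mathsf G_D(z,z_j)\le C.
\end{equation}

Suppose that all $X^j$ are regular, and let $z_j\in\Omega$ be non-exceptional. On $D(z_j,d_jL^{-4})$, the function $e^{U_{X^j}}$ is comparable to the modulus of a holomorphic function. Since (c) fails, the Cauchy estimates show that $U_{X^j}\ge U_{X^j}(z_j)-C$ on $D_j=D(z_j,r_j)$, where $r_j=d_jL^{-b'}$ and $b'$ is a large constant. The functions $\overline U_{X^j}$ and $h$ vary by $\bigO(1)$ on $D_j$. Furthermore $w_X\ge w_{X^j}+\ln(|\cdot-z_j|/d_j)-C$ there. Since (b) fails, the function
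\[
\Psi=w_X-h+\sum_{\text{exc.}}\mathsf G_D(\cdot,z_j)+\sum_{\text{non-exc.}}\ln_+\frac{r_j}{|\cdot-z_j|}+n^{2/3}\big(4L^2y^2-|\cdot-p|^2\big)
\]
is at least $-C\ln L$ on each $D_j\cap\Omega$. It is superharmonic in the rest of $\Omega$ and nonnegative on $\Gamma\cap\partial\Omega$. On the arc $\partial\Omega\setminus\Gamma$, whose harmonic measure from $z$ is $\bigO(1/L)$, it is at least $-|w_X|-CL$.

We apply the minimum principle at $z$ and take expectations. The arc contributes $\bigO(1)$. So do the last three terms of $\Psi(z)$, by \eqref{exc} and Lemma \ref{lem:density}. The irregular event is negligible by the Cauchy--Schwarz inequality. Thus
\begin{equation}\label{lower}
\E\big(h(z)-w_X(z)\big)_+\le C\ln L.
\end{equation}

\emph{Upper bound.} By \eqref{lower}, it suffices to show that $\E w_X(z)\le h(z)+C\ln L$. By \eqref{up}, Lemma \ref{lem:density} and Jensen's inequality, $\E w_X\le\kappa L+C\ln L$ throughout \eqref{range}. This is enough if $\beta\le4$ or $d(z)\ge g_s$.

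Otherwise, the function $\E w_X-h+n^{2/3}|\cdot-p|^2$ is subharmonic in the strip $\{0<d<g_s\}\cap D(p,Lg_s)$. It is at most $C\ln L$ on the two long sides. It is at most $CL$ on the two ends, whose harmonic measure is $\bigO(e^{-cL})$. The maximum principle finishes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:gap}]
Let $s=0$. For every $\beta$, Proposition \ref{prop:profile} states that, in the range \eqref{range} and in $L^1$,
\begin{equation}\label{wfinal}
w_X=\kappa L-\pi n\rho\,(g-d)_+^2+\bigO(\ln L).
\end{equation}

(i) Let $\delta=\sqrt{(\ln L)/n}$. Let $f_1$ be a function of $d$ which is a majorant or a minorant of $\one_{d\le y}$, smoothed at scale $\delta$. Let $f_2$ be a smooth step from $1$ to $0$ on $L\le\sqrt n\,d\le2L$. We define both near $\Gamma$, and extend both into $G$ by the same fixed cutoff. By \eqref{crude} and \eqref{green}, $\E|\int f_2\,d(X-m)|\le C\sqrt n$. Since $\overline U_X$ is harmonic, \eqref{wfinal} and integration by parts along the normals give
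\[
\int(f_1-f_2)\,d(X-m)=\frac1{2\pi}\int w_X\Delta(f_1-f_2)\,dA=n\int_\Gamma\rho\,(g-y)_+\,|dz|+\bigO\Big(\frac{\ln L}\delta+n\delta\Big)
\]
in $L^1$. Finally, $\int f_1\,dm=n\int_\Gamma(\sigma+\rho y)\,|dz|+\bigO(n\delta)$. This proves (i).

(ii) The lower bound follows from \eqref{up} and \eqref{wfinal}. For $d\ge g$, the upper bound is Lemma \ref{lem:density}. It remains to treat $\beta>4$ and $d<g$.

First let $d(z)=d_0:=1/(L\sqrt n)$, and let $Y$ be regular. In the half-disk $\Omega$ of the previous proof, $\Delta w_Y\ge-Cn$ and $w_Y\le C\ln(n/d)$, while $w_Y=0$ on $\Gamma$. Hence $w_Y(z)\le C+CnLy^2\le C$. By \eqref{crude} and \eqref{down}, $R(z)\le L^Cn^{1-\beta\kappa}$.

Now fix $p\in\Gamma$. The function
\[
\ln(R/n)+\pi\beta n\rho(p)\,(g(p)-d)^2+n^{2/3}|\cdot-p|^2
\]
is subharmonic in $\{d_0<d<g(p)\}\cap D(p,Lg(p))$. It is at most $C\ln L$ on the long sides and at most $CL$ on the ends. The maximum principle gives the upper bound in (ii).
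\end{proof}

\section{Proof of Theorem \ref{thm:hole}}\label{sec:hole}

From now on $\rho$ is constant near $\overline G$. We write $K(m,\Sigma)$ for $K(m,\one_\Sigma dA)$. If the plane is dilated by a factor $r$, keeping the mass $N$ of $m$ and the values of the density of $\lambda$, then
\begin{equation}\label{scaling}
\ln K\quad\text{increases by}\quad\Big(2-\frac\beta2\Big)N\ln r=-2\beta\kappa N\ln r.
\end{equation}
Let $S$ satisfy $\frac12M_0L\le\sqrt n\,S\le M_0L$, and be such that $N_w:=m_S(\partial G)$ is an integer. The constant $M_0$ will be taken large at the end. We first open a channel of width $S$ in the background.

\begin{lemma}\label{lem:open}
We have
\[
\ln K(m_0,\lambda_h)=\ln K(m_S,\lambda_h)-\beta\kappa L\,n\rho S\,|\partial G|+C_4\sqrt n\,L^{3/2}+\bigO(\sqrt n\,L\ln L).
\]
\end{lemma}
\begin{proof}
The first variation of $F(X,m)$ with respect to $m$ is $U_X$. Therefore
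\[
\frac d{ds}\ln K(m_s,\lambda_h)=\beta n\rho\int_{d(z)=s}\E\big[U_X(z)-U_X(p(z))\big]\,|dz|.
\]
In the arclength parameter, $\omega_z$ is within $\bigO(\sqrt s)$ in total variation of a Cauchy law of scale $s$ centered at $p(z)$. So both $\int\omega_z\,|dz|$ and the image of $|dz|$ under $p$ are within $\bigO(\sqrt s)$ of arclength on $\partial G$. By \eqref{crude}, we may replace the integrand by $\E w_X(z)$, with a negligible error.

The range $s\le n^{-1/2}$ contributes $\bigO(\sqrt nL)$. For larger $s$, Proposition \ref{prop:profile} gives $\E w_X=\kappa L-\pi n\rho(g_s-s)^2+\bigO(\ln L)$, for every $\beta$. Finally,
\[
\int_0^S(g_s-s)^2\,ds=\frac23g^3+\bigO\Big(\frac{g^4}S\Big),\qquad\frac23\pi\beta n^2\rho^2g^3\,|\partial G|=C_4\sqrt n\,L^{3/2}.\qedhere
\]
\end{proof}

Next we treat the wall alone. Let $m_w=n\sigma_S\,|dz|$ be the restriction of $m_S$ to $\partial G$. Up to the sign convention for curvature, $\sigma_S=\sigma+\rho S+\frac12\rho S^2\cdot(\text{curvature})$. This function is real-analytic, uniformly in $n$.

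\begin{lemma}\label{lem:wall}
There is a constant $f_w=f_w(\beta)$ such that, if $\Sigma=\{z\notin G:d(z)\le\eta\}$ with $cL/\sqrt n\le\eta\le S$, then
\[
\ln K(m_w,\Sigma)=n\int_{\partial G}\sigma_S\big(f_w+2\beta\kappa\ln(n\sigma_S)\big)\,|dz|+\bigO(\sqrt n\,L).
\]
\end{lemma}
\begin{proof}
\emph{Step 1: reduction to triangles.} We may replace $\eta$ by a small fixed $\eta_0$. Indeed, by Lemma \ref{lem:apriori} and \eqref{green}, the enlarged gas has $\bigO(L/\eta)$ points with $d>\eta$, with high probability. By Lemma \ref{lem:region}, the error is $\bigO(L^2/\eta)=\bigO(\sqrt nL)$.

Divide $\partial G$ into a bounded number of short arcs of integer masses $N_i$, separated by gaps of mass between $1$ and $2$. Let $m_i$ be the restriction of $m_w$ to the $i$th arc. Parametrize this arc by $\psi_i:[0,N_i/n]\to\partial G$, with $|\psi_i'|=1/\sigma_S$ and with $G$ on the right. Define
\[
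T_N=\{x+it:0\le t\le\min(x,N-x)\},\qquad\mathsf a(N)=\ln K\big(dx|_{[0,N]},T_N\big).
\]
If the arcs are short enough, then $\psi_i$ extends conformally to a fixed neighborhood of $T_{N_i}/n$, and $\Sigma_i=\psi_i(T_{N_i}/n)$ lies in $\{d\le\eta_0\}$.

Let $\delta(z)$ be $1/n$ plus the distance from $z$ to the endpoints of the arcs. Outside $\bigcup\Sigma_i$ we have $d\ge c\delta$ or $\delta\le C/n$. This region is covered by $\bigO(L)$ disks, each containing $\bigO(L)$ points with high probability. By Lemmas \ref{lem:lipschitz} and \ref{lem:region}, we may pass to the gas $(\sum m_i,\bigcup\Sigma_i)$ with an error $\bigO(L^3)$.

\emph{Step 2: separation of the triangles.} Call a signed measure $\nu$ \emph{small} if $|\int f\,d\nu|\le L^C$ whenever $f$ is supported in a fixed large disk and $|\nabla^kf|\le\delta^{-k}$ for $k=0,1,2$. By Lemma \ref{lem:apriori} and \eqref{green}, $X-m$ is small with high probability, for each gas considered in this proof.

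There are cutoffs $\chi_i$, equal to $1$ near $\Sigma_i$, with $|\nabla^k\chi_i|\le C\delta^{-k}$, and such that $|\xi-\xi'|\ge c(\delta(\xi)+\delta(\xi'))$ for $\xi\in\supp\chi_i$, $\xi'\in\supp\chi_j$ and $i\ne j$. Multiplication by $\chi_i$ preserves smallness. Applying the definition in each variable of $\chi_i(\xi)\chi_j(\xi')\ln|\xi-\xi'|$, we see that small measures on different $\Sigma_i$ have mutual energy $\bigO(L^C)$.

Sampling the gases $(m_i,\Sigma_i)$ independently now gives the lower bound in
\begin{equation}\label{split}
\ln K\Big(\sum m_i,\bigcup\Sigma_i\Big)=\sum\ln K(m_i,\Sigma_i)+\bigO(L^C).
\end{equation}
Conversely, sample $X$ from the joint gas. With high probability $X_i=X\cap\Sigma_i$ has $N_i+k_i$ points, where $k_i=\bigO(L^C)$. Put $m_i'=(1+k_i/N_i)m_i$. Then $X_i-m_i'$ is small, and
\[
F\Big(X,\sum m_i\Big)=F\Big(X,\sum m_i'\Big)+\bigO(L^C)=\sum F(X_i,m_i')+\bigO(L^C).
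\]
Summing over the $k_i$ and using Lemma \ref{lem:lipschitz}, we obtain the upper bound in \eqref{split}.

\emph{Step 3: straightening.} Let $m=n\,dx$ on $[0,N_i/n]$, let $X$ have $N_i$ points, and let $\nu=X-m$. Then
\[
F(\psi_iX,m_i)=F(X,m)+\frac12\sum_j\ln|\psi_i'(z_j)|-\frac12\iint\ln\Big|\frac{\psi_i(\xi)-\psi_i(\xi')}{\xi-\xi'}\Big|\,d\nu\,d\nu.
\]
The kernel is smooth. With high probability, in either of the two gases, the last term is thus $\bigO(L^C)$, and $\sum_j\ln|\psi_i'(z_j)|=\int\ln|\psi_i'|\,dm+\bigO(L^C)$. Including the Jacobian and using \eqref{scaling}, we get
\[
\ln K(m_i,\Sigma_i)=\mathsf a(N_i)+2\beta\kappa\int\ln(n\sigma_S)\,dm_i+\bigO(L^C).
\]

\emph{Step 4: the limit.} Apply Steps 1 and 2, with $n=N+N'$ and after scaling by $1/n$, to the inclusion $T_{N-1}\cup(T_{N'-1}+N)\subset T_{N+N'-1}$. This gives
\[
\mathsf a(N+N'-1)=\mathsf a(N-1)+\mathsf a(N'-1)+\bigO\big(\ln^C(N+N')\big),\qquad N,N'\ge2.
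\]
Hence $\lim_k2^{-k}\mathsf a(2^kN-1)$ exists, is additive in $N$, and differs from $\mathsf a(N-1)$ by $\bigO(\ln^CN)$. So $\mathsf a(N)=f_wN+\bigO(\ln^CN)$ for some $f_w$, and the lemma follows.
\end{proof}

It remains to decouple the wall from the bulk and to evaluate the bulk. We dilate the plane by $\sqrt{n\rho}$, so that the bulk density near $G$ is $1$ and $|\partial G|$ is of order $\sqrt n$.

Let $\hat X$ be obtained by spreading each point of $X$ uniformly over a circle of radius $1$. Let $\gamma(z)$ be $\ln\frac1{|z|}$ minus the mutual energy of two such circles with centers $0$ and $z$. Then $\gamma\ge0$, $\gamma\ge c$ on $\{|z|\le1\}$, and $\gamma=0$ on $\{|z|\ge2\}$. For a pair $(m,\lambda)$ and a Borel set $\Omega$, let $\Omega^\circ=\{z:\dist(z,\C\setminus\Omega)>1\}$ and
\begin{gather*}
\cE_\Omega(X)=\min\Big\{\frac1{4\pi}\int_{\Omega^\circ}|E|^2\,dA\;:\;\operatorname{div}E=2\pi(\hat X-m)\text{ in }\Omega^\circ\Big\}+\sum_{j<k}\gamma(z_j-z_k),\qquad X\subset\Omega,\\
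d\hat\lambda(z)=e^{\beta\int\ln_+\frac1{|z-\xi|}dm(\xi)}\,d\lambda(z),\qquad\cP(\Omega)=\ln\sum_{k\ge0}\frac1{k!}\int_{\Omega^k}e^{-\beta\cE_\Omega}\,d\hat\lambda^{\otimes k}.
\end{gather*}
The energy $\cE_\C(X)$ is infinite unless $X$ has $N$ points. In that case it equals $F(X,m)+\sum_j\int\ln_+\frac1{|z_j-\xi|}\,dm(\xi)$. Hence $\cP(\C)=\ln K(m,\lambda)$.

The number $\cP(\Omega)$ depends only on $(m,\lambda)$ within distance $1$ of $\Omega$. It is additive over sets at distance more than $2$. Restricting fields shows that
\begin{equation}\label{shrink}
\cP(\Omega)\le\cP(\Omega')+\hat\lambda(\Omega\setminus\Omega'),\qquad\Omega'\subset\Omega.
\end{equation}
The next lemma is a converse. Tame pairs are defined in Appendix \ref{app}.

\begin{lemma}\label{lem:glue}
Let $(m,\lambda)$ be tame, with $m\ge0$. Let $B$ be a closed set, $\tau=\dist(\cdot,B)$, $W=ML$ and $B_W=\{\tau<W\}$. Assume the following.
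\begin{itemize}
\item[(i)] Within distance $1$ of $B_W\setminus B$, we have $\lambda=dA$ and $m\le dA$.
\item[(ii)] Each layer $\{t<\tau\le t+1\}$, $0\le t<W$, has area at most $C_0\sqrt n$, and $\hat\lambda(B)=\bigO(\sqrt nL)$.
\item[(iii)] $\cP(B_W)\ge-C\sqrt nL$.
\end{itemize}
If $M$ is large enough, depending only on $\beta$, $C_0$ and the tameness exponent, then
\[
\ln K(m,\lambda)=\cP(\C\setminus B)+\bigO(\sqrt n\,L).
\]
\end{lemma}
\begin{proof}
By \eqref{shrink} and (iii), it suffices to prove that
\begin{equation}\label{gluegoal}
e^{\cP(\C\setminus B)+\cP(B_W)}\le e^{C\sqrt nL}K(m,\lambda).
\end{equation}
The left side is an integral over $X\subset\C\setminus B$ and $X'\subset B_W$. Let $E,E'$ be the minimizing fields, and let $\cE=\cE_{\C\setminus B}(X)+\cE_{B_W}(X')$.

Divide the plane into square cells of side $\frac12$. A cell with $k$ points has pair energy at least $ck(k-1)$. Also $\hat\lambda\le e^{n^C}\lambda$, with $\hat\lambda=\lambda$ outside $n^C$ cells. So the integral of $e^{-\beta\cE/2}$ is at most $e^{n^C}$. On the other hand, $K(m,\lambda)\ge e^{-n^C}$ by Lemma \ref{lem:lipschitz} with $m'=0$. We may therefore assume that $\cE\le n^C$.

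\emph{Gluing in a given layer.} For $1\le k\le W/20-2$, let $A_k=\{20k\le\tau<20k+20\}$. Let $\sqrt n\,e_k$ be $\frac1{4\pi}\int_{A_k}|E|^2$ plus the pair energy of $X\cap A_k$. Define $e_k'$ likewise from $(X',E')$. Let $\chi$ be the piecewise linear function of $\tau$ which is $0$ for $\tau\le20k+9$ and $1$ for $\tau\ge20k+11$. Put
\[
X''=\big(X\cap\{\tau>20k+12\}\big)\cup\big(X'\cap\{\tau<20k+8\}\big),\qquad E''=\chi E+(1-\chi)E'.
\]
Then $\operatorname{div}E''=2\pi(\hat X''-m-\nu_0)$ in $\C$. The defect $\nu_0$ is supported in $\{|\tau-20k-10|\le3\}$. It consists of $-\frac1{2\pi}\nabla\chi\cdot(E-E')$ and of parts of the circles of discarded points. Its mass is an integer, because $E''\in L^2(\C)$.

Replace $\nu_0$ by its average on each cell. We correct $E''$ by solving a Neumann problem in each cell. Since squared occupation numbers are controlled by the pair energy, the correction has squared $L^2$ norm at most $C\sqrt n(1+e_k+e_k')$. It is supported in $A_k$. Next round the masses of these cells to multiples of $n^{-C'}$, for a large integer $C'$, keeping their sum. Since $\cE\le n^C$, the additional correction changes the energy by at most $1$. Call the resulting defect $\nu$. By the Cauchy--Schwarz inequality,
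\[
\|\nu\|\le C\sqrt n\,\big(1+\sqrt{e_k}+\sqrt{e_k'}\big),\qquad\sum_{z\in X''}\int\ln_+\frac1{|z-\xi|}\,d|\nu|(\xi)\le C\sqrt n\,(1+e_k+e_k').
\]
There are at most $e^{C\sqrt nL}$ possibilities for $(k,\nu)$, and each pair $(m+\nu,\lambda)$ is tame.

Let $\cE_\nu(X'')=F(X'',m+\nu)+\sum_{z\in X''}\int\ln_+\frac1{|z-\xi|}\,dm(\xi)$. The partition function of $\cE_\nu$ with respect to $\hat\lambda$ is $K(m+\nu,\lambda)$. By Lemma \ref{lem:lipschitz}, it is at most $e^{\beta C_*L(1+\|\nu\|)}K(m,\lambda)$ for some $C_*$. The construction discards the energy of $(X,E)$ in the layers $j<k$, and that of $(X',E')$ in the layers $j>k$. Hence, with a constant $C_\sharp$ independent of $M$,
\begin{equation}\label{budget}
\frac{\cE_\nu(X'')+C_*L\|\nu\|-\cE}{\sqrt n}\le CL+\Big[C_\sharp\big(e_k+L\sqrt{e_k}\big)-\sum_{j<k}e_j\Big]+\Big[C_\sharp\big(e_k'+L\sqrt{e_k'}\big)-\sum_{j>k}e_j'\Big].
\end{equation}

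\emph{Choice of the layer.} Let $t_k=L+\sum_{j<k}e_j$. If the first bracket exceeds $L$, then
\[
t_{k+1}-t_k=e_k\ge c\min(t_k,t_k^2/L^2).
\]
So $C(1+L^2/t)$ such indices suffice to increase $t_k$ from $t$ to $2t$. Since $L\le t_k\le n^C$, there are at most $CL$ of them, with $C$ independent of $M$. The same holds for the second bracket. If $M$ is large, some $k$ therefore makes both brackets at most $L$. By \eqref{budget},
\[
e^{-\beta\cE}\le e^{C\sqrt nL}\sum_{k,\nu}e^{-\beta C_*L\|\nu\|}\,e^{-\beta\cE_\nu(X'')},
\]
where a term is zero unless $X''$ and $m+\nu$ have the same mass. In each term, the discarded points integrate to at most $e^{2\hat\lambda(B_W\setminus B)}\le e^{C\sqrt nL}$. The integral over $X''$ gives $K(m+\nu,\lambda)$. This proves \eqref{gluegoal}.
\end{proof}

In the applications below, $m=\one_AdA$ and $\lambda\ge m$ on $B_W$, for a set $A$ with $|A\cap B_W|=\bigO(\sqrt nL)$. The sets $A$ and $B$ are bounded by lattice squares and by curves parallel to $\partial G$ at distance $\bigO(L)$ from it. Condition (iii) is then checked as follows.

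Put one point in the middle quarter of each unit lattice square contained in $A\cap B_W$. Each point, together with the background on its square, is the source of a field with $\bigO(1)$ energy and with support of diameter $\bigO(1)$. The remaining background lies within distance $2$ of $\partial B_W$ or of a curved part of $\partial A$. Its flux is carried to $\partial B_W^\circ$ along transversal segments of length $\bigO(L)$, by a bounded field. The total energy is $\bigO(\sqrt nL)$, and these configurations have measure at least $e^{-C\sqrt nL}$.

\begin{lemma}\label{lem:bulk}
Let $\cP_{\rm flat}$ denote $\cP$ for $m=\lambda=dA$, and let $G_t=\{\dist(\cdot,G)<t\}$. There is a constant $f_b=f_b(\beta)$ such that, for $0<t\le CL$,
\[
\cP_{\rm flat}(G_t)=f_b|G_t|+\bigO(\sqrt n\,L).
\]
\end{lemma}
\begin{proof}
Let $\square_k$ be a lattice square of side $2^k$, and let $\square_k^-$ be the concentric square of side $2^k-4$. Put $b_k=\cP_{\rm flat}(\square_k^-)$. Apply Lemma \ref{lem:glue}, with $4^k$ in place of $n$, to $m=\lambda=\one_{\square_k}dA$. We take $\C\setminus B$ to be first $\square_k^-$, and then the union of four translates of $\square_{k-1}^-$. This gives
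\[
\ln K(m,\lambda)=b_k+\bigO(k2^k)=4b_{k-1}+\bigO(k2^k).
\]
Hence $b_k=f_b4^k+\bigO(k2^k)$ for some $f_b\in\R$.

We claim that $\cP_{\rm flat}(\Omega)\ge f_b|\Omega|$ if $\Omega$ is a union of $\mathsf n$ unit lattice squares. The sets $\Omega_x=(\Omega+x)\cap\square_k^-$, $x\in\mathbb Z^2$, cover each point of $\square_k^-$ exactly $\mathsf n$ times. Thus $\mathsf n\,\cE_{\square_k^-}(X)\ge\sum_x\cE_{\Omega_x}(X\cap\Omega_x)$. We now use Finner's inequality \cite{Fin}. It states that if $f_x\ge0$ depends on a set of coordinates of a product measure space, and each coordinate belongs to exactly $\mathsf n$ of these sets, then $\int\prod f_x^{1/\mathsf n}\le\prod(\int f_x)^{1/\mathsf n}$, where each $f_x$ is integrated over its own coordinates. We take as coordinates the configurations in the unit squares, and obtain $\mathsf n\,b_k\le\sum_x\cP_{\rm flat}(\Omega_x)$. The $\bigO(2^k)$ truncated translates contribute at most $C\mathsf n$ each, by \eqref{shrink}. Dividing by $4^k$ and letting $k\to\infty$ proves the claim.

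Now choose $2^k$ of order $\sqrt n$ so that $G_t$ lies in the middle half of $\square_k$. Let $\Omega'=\square_k^-\setminus\overline{G_{t+4}}$. Covering by lattice squares and using the claim and \eqref{shrink}, we get
\[
\cP_{\rm flat}(G_t)\ge f_b|G_t|-C\sqrt n,\qquad\cP_{\rm flat}(\Omega')\ge f_b|\Omega'|-C\sqrt n.
\]
Lemma \ref{lem:glue} with $\C\setminus B=G_t\cup\Omega'$ shows that the two left sides add up to $f_b4^k+\bigO(\sqrt nL)$. The lemma follows.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:hole}]
We continue in the dilated plane, with $d=\dist(\cdot,G)$ and $S'=\sqrt{n\rho}\,S$. For large $n$, the constant $C_0$ and the tameness exponent in Lemma \ref{lem:glue} do not depend on $M_0$. So we may fix $M$, and then choose $M_0$ such that $S'\ge4W$. We apply that lemma three times:
\begin{itemize}
\item to $(m_S,\lambda_h)$, with $B=\{2W\le d\le S'+2\}$;
\item to $(m_w,\Sigma)$, where $\Sigma=\{z\notin G:d\le3W\}$, with $B=\{d\ge2W\}$;
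\item to $(n\mu,\lambda_0)$, with $B=\{S'-2\le d\le S'+2\}$.
\end{itemize}
The first two pairs have the same value $\cP_{\rm in}$ of $\cP(\{d<2W\})$. The first and third have the same value $\cP_{\rm out}$ of $\cP(\{d>S'+2\})$. Up to errors $\bigO(\sqrt nL)$, the three values of $\ln K$ are therefore
\[
\cP_{\rm in}+\cP_{\rm out},\qquad\cP_{\rm in},\qquad f_bN_w+\cP_{\rm out}.
\]
Here we used Lemma \ref{lem:bulk} and $|G_{S'}|=N_w$.

We return to the original scale by \eqref{scaling}, apply Lemma \ref{lem:wall}, and put $c(\beta)=f_w-f_b$. Since $\sigma_S=\sigma+\rho S+\bigO(S^2)$,
\begin{align*}
\ln\frac{K(m_S,\lambda_h)}{K(n\mu,\lambda_0)}&=\ln K(m_w,\Sigma)-N_w\big(f_b+\beta\kappa\ln(n\rho)\big)+\bigO(\sqrt nL)\\
&=n\int_{\partial G}\sigma_S\Big(c(\beta)+\beta\kappa L+\beta\kappa\ln\frac{\sigma_S^2}\rho\Big)|dz|+\bigO(\sqrt nL)\\
&=C_2\,nL+C_3\,n+\beta\kappa L\,n\rho S\,|\partial G|+\bigO(\sqrt nL).
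\end{align*}
The term containing $S$ cancels the one in Lemma \ref{lem:open}. Since $m_0=n\mu_h$, the theorem follows from \eqref{start}.
\end{proof}

\appendix
\section{A priori estimates}\label{app}

Let $m$ be a signed measure of integer mass $N\ge0$. We call $(m,\lambda)$ \emph{tame}, with exponent $\vartheta\ge1$, if the following hold.
\begin{itemize}
\item $\supp m\subset D(0,n^\vartheta)$, and $|m|(D(z,r))\le n^\vartheta r^{1/\vartheta}$ for all disks.
\item $0\le\lambda\le dA$ and $\int(1+|z|)\,d\lambda\le n^\vartheta$.
\item Each point of $\supp m$ lies in a closed triangle $T$, of diameter at most $1$ and inradius at least $n^{-\vartheta}$, on which $\lambda\ge n^{-\vartheta}dA$.
\end{itemize}
All the gases used above are tame with a fixed exponent. The constants in this appendix depend only on $\vartheta$ and $\beta$.

The first condition implies that $V_m$ varies by at most $1$ on disks of radius $n^{-C}$. For a configuration $Y$ of at most $n^C$ points and a point $\xi$ in such a triangle $T$,
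\begin{equation}\label{markov}
\int_Te^{\beta U_Y}\,d\lambda\ge n^{-C}e^{\beta U_Y(\xi)}.
\end{equation}
To see this, shrink $T$ about $\xi$ by a factor $n^{-C}$, so that $V_m$ is constant on it up to $\bigO(1)$. Let $P(z)=\prod_{\xi'\in Y}(z-\xi')$. By the Markov inequality for polynomials on convex sets \cite{Wil}, $\max_T|\nabla P|\le C(\deg P)^2\max_T|P|/\operatorname{inradius}(T)$. So $|P|\ge\frac12\max_T|P|$ on a subset of $T$ of area at least $n^{-C}$.

If $m\ge0$ and $Y$ has $N-1$ points, then $U_Y$ is subharmonic off $\supp m$ and tends to $-\infty$ at infinity. In this case we can choose $\xi$ in \eqref{markov} with $U_Y(\xi)=\max_\C U_Y$.

\begin{lemma}\label{lem:apriori}
Let $(m,\lambda)$ be tame, with $m\ge0$ and $N\ge1$. Let $t\ge0$ and $\Lambda=L+t$. With probability at least $1-e^{-t}$, we have $|z_j|\le e^{C\Lambda}$ for all $j$, and
\[
-C\Lambda-\ln_+\frac1{\dist(z,X)}\le U_X(z)\le C\Lambda,\qquad z\in\C.
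\]
On the same event, these bounds hold with $X^j$ in place of $X$ for $|z|\le e^{C\Lambda}$. Moreover, the one-point function is at most $n^C$.
\end{lemma}
\begin{proof}
By \eqref{markov}, the law of $z_j$ given $X^j$ has density at most $n^Ce^{\beta(U_{X^j}-\max U_{X^j})}$ with respect to $\lambda$. This bounds the one-point function. It also shows that, with probability at least $1-e^{-t}$,
\[
|z_j|\le e^{C\Lambda}\quad\text{and}\quad U_{X^j}(z_j)\ge\max U_{X^j}-C\Lambda\qquad\text{for all }j.
\]
The function $U_X$ vanishes at infinity, and attains its maximum $U_*\ge0$ on $\supp m$. Since $U_X=U_{X^j}+\ln|\cdot-z_j|$, we get $U_{X^j}(z_j)\ge U_*-C\Lambda$.

Apply the Cauchy estimates to $\prod_{k\ne j}(z-z_k)$ on $D(z_j,n^{-C})$. They give $U_{X^j}=U_{X^j}(z_j)+\bigO(1)$ on the closed disk $D_j$ with center $z_j$ and radius $e^{-C'\Lambda}$. Hence $U_X\ge U_*-C\Lambda$ on each $\partial D_j$. Outside these disks $U_X$ is superharmonic, including at infinity, so the same bound holds there. At infinity it gives $U_*\le C\Lambda$. Evaluating on $\partial D_j$ then gives $U_{X^j}(z_j)=\bigO(\Lambda)$. All the claims follow.
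\end{proof}

\begin{lemma}\label{lem:lipschitz}
Let $(m,\lambda)$ and $(m',\lambda)$ be tame, where $m\ge0$ is nonzero and $m'$ may be signed. Then
\[
\ln K(m',\lambda)\le\ln K(m,\lambda)+CL\big(1+\|m-m'\|\big).
\]
\end{lemma}
\begin{proof}
Choose $\theta\in[0,1)$ so that $m''=m+(m'-m)_++\theta m/\|m\|$ has integer mass. Both $m''-m'$ and $m''-m$ are nonnegative, with integer masses at most $1+\|m-m'\|$. We go from $m'$ up to $m''$, and then down to $m$, along line segments and in steps of unit mass.

Consider two consecutive backgrounds $\tilde m$ and $\tilde m+\delta$. Since $\delta$ is a tame probability measure, $V_\delta=\bigO(L)$ on $D(0,n^C)$. With $U_Y$ defined from $\tilde m$, we have
\begin{equation}\label{onestep}
F(Y\cup\{z\},\tilde m+\delta)=F(Y,\tilde m)-U_Y(z)+\int U_Y\,d\delta+\bigO(L),\qquad|z|\le n^C.
\end{equation}
Apply \eqref{markov} at a point $\xi\in\supp\delta$ with $U_Y(\xi)\ge\int U_Y\,d\delta$. This gives $K(\tilde m+\delta,\lambda)\ge n^{-C}K(\tilde m,\lambda)$, which handles the steps up.

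In the steps down, $\tilde m\ge0$. Apply Lemma \ref{lem:apriori} to the gas $(\tilde m+\delta,\lambda)$, and note that $\int\ln_+(1/\dist(\cdot,Y))\,d\delta\le CL$. With probability at least $\frac12$, we have $|z|\le n^C$, $U_Y(z)\le CL$ and $\int U_Y\,d\delta\ge-CL$. On this event, \eqref{onestep} is at least $F(Y,\tilde m)-CL$. Integrating over $z$ gives $K(\tilde m+\delta,\lambda)\le n^CK(\tilde m,\lambda)$.
\end{proof}

\begin{lemma}\label{lem:region}
Let $m\ge0$ and $\Sigma'\subset\Sigma$, with $(m,\one_\Sigma dA)$ and $(m,\one_{\Sigma'}dA)$ tame. Suppose that, with probability at least $\frac12$, the gas on $\Sigma$ has at most $k$ points in $\Sigma\setminus\Sigma'$. Then
\[
0\le\ln K(m,\Sigma)-\ln K(m,\Sigma')\le CL(1+k).
\]
\end{lemma}
\begin{proof}
Let $p_j$ be the probability of having exactly $j$ points in $\Sigma\setminus\Sigma'$. By \eqref{markov}, we have $\int_{\Sigma\setminus\Sigma'}e^{\beta U_Y}dA\le n^C\int_{\Sigma'}e^{\beta U_Y}dA$ for every $Y$ with $N-1$ points. Hence $p_j\le n^Cp_{j-1}$, and $\frac12\le\sum_{j\le k}n^{Cj}p_0$. Since $p_0=K(m,\Sigma')/K(m,\Sigma)$, the lemma follows.
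\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Adh} K. Adhikari, Hole probabilities for $\beta$-ensembles and determinantal point processes in the complex plane, \emph{Electron. J. Probab.} \textbf{23} (2018).
\bibitem{AFLS} M. Allard, P. J. Forrester, S. Lahiry and B.-J. Shen, Partition function of 2D Coulomb gases with radially symmetric potentials and a hard wall, arXiv:2506.14738.
\bibitem{Am} Y. Ameur, A localization theorem for the planar Coulomb gas in an external field, \emph{Electron. J. Probab.} \textbf{26} (2021).
\bibitem{ACCL1} Y. Ameur, C. Charlier, J. Cronvall and J. Lenells, Exponential moments for disk counting statistics at the hard edge of random normal matrices, arXiv:2207.11092.
\bibitem{ACCL} Y. Ameur, C. Charlier, J. Cronvall and J. Lenells, Disk counting statistics near hard edges of random normal matrices: the multi-component regime, \emph{Adv. Math.} \textbf{441} (2024), arXiv:2210.13962.
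\bibitem{AR} Y. Ameur and J. L. Romero, The planar low temperature Coulomb gas: separation and equidistribution, arXiv:2010.10179.
\bibitem{AS} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, \emph{Ann. Probab.} \textbf{49} (2021).
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} \textbf{23} (2019).
\bibitem{Ch1} C. Charlier, Large gap asymptotics on annuli in the random normal matrix model, \emph{Math. Ann.} \textbf{388} (2024).
\bibitem{Ch2} C. Charlier, Hole probabilities and balayage of measures for planar Coulomb gases, arXiv:2311.15285.
\bibitem{CW} J. Cronvall and A. Wennman, A direct approach to soft and hard edge universality for random normal matrices, arXiv:2511.18628.
\bibitem{Fin} H. Finner, A generalization of H\"older's inequality and some probability inequalities, \emph{Ann. Probab.} \textbf{20} (1992).
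\bibitem{For} P. J. Forrester, Some statistical properties of the eigenvalues of complex random matrices, \emph{Phys. Lett. A} \textbf{169} (1992).
\bibitem{GNS} A. Yu. Grosberg, T. T. Nguyen and B. I. Shklovskii, The physics of charge inversion in chemical and biological systems, \emph{Rev. Mod. Phys.} \textbf{74} (2002).
\bibitem{JLM} B. Jancovici, J. L. Lebowitz and G. Manificat, Large charge fluctuations in classical Coulomb systems, \emph{J. Stat. Phys.} \textbf{72} (1993).
\bibitem{Joh} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, \emph{Duke Math. J.} \textbf{91} (1998).
\bibitem{LS} T. Lebl\'e and S. Serfaty, Large deviation principle for empirical fields of Log and Riesz gases, \emph{Invent. Math.} \textbf{210} (2017).
\bibitem{Noda} K. Noda, Asymptotics for partition functions of random normal matrix models with singularities, arXiv:2609.25307.
\bibitem{SaTo} E. B. Saff and V. Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.
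\bibitem{ST} L. \v Samaj and E. Trizac, Counter-ions at charged walls: two-dimensional systems, \emph{Eur. Phys. J. E} \textbf{34} (2011), arXiv:1012.4983.
\bibitem{Th} E. Thoma, A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits, arXiv:2501.02733.
\bibitem{Wil} D. R. Wilhelmsen, A Markov inequality in several dimensions, \emph{J. Approx. Theory} \textbf{11} (1974).
\end{thebibliography}

\end{document}
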